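# Avoidance of Arbitrary Traps by Noisy Gradient and Subgradient Algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ergodic theory of weak asymptotic pseudotrajectories locates a stochastic approximation process on the Birkhoff center of its mean dynamics. For a subgradient inclusion this is the whole critical set, and known results exclude saddle points only under hyperbolicity, genericity or other structural assumptions. We remove these assumptions. Let $f$ be analytic, or $C^3$ and definable, on $\mathbb R^d$. We prove that gradient descent with symmetric isotropic noise and step sizes $n^{-\alpha}$, $\alpha<2/(d+3)$, almost surely either is unbounded or converges to a strict local minimum set of $f$. The exponent cannot be improved, even for polynomials. The same conclusion holds for every locally Lipschitz definable function and every bounded stochastic subgradient oracle, when a polynomially decreasing Gaussian noise is added.

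## 1. Introduction

Let $f:\mathbb R^d\to\mathbb R$ be locally Lipschitz, with Clarke subdifferential $\partial f$, and consider the set-valued dynamical system induced by
$$\dot x\in-\partial f(x).\tag{1}$$
Noisy gradient and subgradient algorithms are stochastic approximations of (1). The limit sets of such processes were described by Benaïm, Hofbauer and Sorin (2005). Their statistical behavior is governed by the following result, which extends a theorem of Benaïm and Schreiber (2000).

**Theorem A** (Faure and Roth (2013)). *For a weak asymptotic pseudotrajectory of a set-valued dynamical system on a compact space, almost surely every weak\* limit point of the empirical measures is invariant, and is therefore supported by the Birkhoff center.*

When $f$ is semialgebraic, or more generally tame, it decreases along the nonconstant solutions of (1) (Davis et al. (2020)). The Birkhoff center is then the set of all critical points. It includes maxima, saddle points, and plateaus from which a descent is possible. One would like to know that the noise discards all of these.

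This is known for traps which repel at a definite rate. Linearly unstable equilibria were treated by Pemantle (1990) and Brandière and Duflo (1996), and normally hyperbolic sets by Benaïm (1999) and Benaïm and Faure (2012). For strict saddles in optimization, see Ge et al. (2015) and Qiu et al. (2026). In the nonsmooth case, Bianchi, Hachem and Schechtman (2024) and Davis, Drusvyatskiy and Jiang (2026) obtain convergence to local minimizers for generic weakly convex functions. Beyond that class, Li (2026) and Li and Hu (2026) give examples of convergence to points which are not minimizers. The latter authors also show that Gaussian noise avoids sharply repulsive points after a generic linear perturbation of $f$.

Degenerate traps have been analyzed in special situations, mainly in dimension one (Pemantle (1991), Brandière (1998), Karatapanis (2021)). Large deviation methods (Gelfand and Mitter (1991), Azizian et al. (2024)) work on exponential time scales, which correspond to logarithmic cooling.

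In this paper, we treat all traps at once, with polynomially decreasing step sizes. For the recursion
$$x_{n+1}=x_n-\gamma_n\big(\nabla f(x_n)+\xi_{n+1}\big)$$
with isotropic noise, we show that every saddle and every plateau with an exit is left within $\gamma_n^{-(d+3)/2-o(1)}$ steps. Bounded trajectories consequently converge to strict local minimum sets when $\gamma_n\asymp n^{-\alpha}$ and $\alpha<2/(d+3)$. A parallel statement holds for nonsmooth functions. In particular, if $f$ has no spurious valley in the sense of Venturi, Bandeira and Bruna (2019), the limit is a global minimum.

The closest earlier results concern the Langevin diffusion. The spectral gap bound of Holley, Kusuoka and Stroock (1989) is polynomial in the temperature when no barrier has to be crossed. Zhang, Liang and Charikar (2017) bound the hitting times of its discretization through a Cheeger constant, provided the step is small compared with that constant. In the recursion above, however, the step is of the same order as the temperature. The chain is not reversible, its invariant measure is unknown, and a Girsanov comparison with the diffusion is lost after about $\gamma^{-2}$ steps, long before the escape.

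Our main observation is that the Gibbs measure of a tame function has only a bounded number of bottlenecks, so that the defect of invariance cannot accumulate. We exploit this through the curve method of Lovász and Simonovits (1993), using the level sets which appear in Morris and Peres (2005). The treatment of the defect is inspired by the symmetrization method of Talenti (1976).

Section 2 contains the two tools: Poincaré inequalities on definable sets and a comparison lemma. The main results (Theorems 3.2 and 3.3) are proved in Section 3. Section 4 shows that the exponent is optimal. Two technical proofs are given in the appendices.

## 2. Isoperimetry for tame functions

### 2.1. Generalities

Fix an o-minimal structure on the real field (see van den Dries (1998)). We call $f$ *tame* if its restriction to every ball is definable. This covers semialgebraic functions, real analytic functions and the usual neural network losses. The closed ball of radius $R$ centered at $0$ is denoted $B_R$, and $|E|$ is the Lebesgue measure of $E$.

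**Definition 2.1.** A *strict local minimum set* of $f$ is a nonempty compact connected set $S$ on which $f$ takes a constant value $b$, and such that $f>b$ on $V\setminus S$ for some neighborhood $V$ of $S$.

**Lemma 2.2.** *Let $f$ be continuous and tame. The interior of $B_{R+1}$ contains finitely many strict local minimum sets; call $\mathcal M_R$ their union. Every $x\in B_R$ lies in a compact connected subset of $\{f\le f(x)\}$ which meets $\mathcal M_R$ or $\partial B_{R+1}$.*

**Proof.** The local minimum values attained in the ball form a countable definable set, hence a finite one. A strict local minimum set with value $b$ is one of the finitely many components of $\{f\le b\}\cap B_{R+1}$. This proves the first claim.

Let $Z$ be the component of $x$ in $\{f\le f(x)\}\cap B_{R+1}$. If $Z$ misses $\partial B_{R+1}$, put $b=\min_Zf$. A component of $\{f\le b\}\cap B_{R+1}$ which meets $Z$ is contained in $Z$ and lies at positive distance from the other components. It is therefore a strict local minimum set. ∎

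### 2.2. Poincaré inequalities on definable sets

The essential point in the next statement is that $M$ does not depend on $\varepsilon$. The proof is in Appendix A.

**Proposition 2.3.** *Let $(E_t)$ be a definable family of subsets of a ball of $\mathbb R^d$, and let $\theta,K>0$. There is an integer $M$ with the following property. For all small $\varepsilon$ and all $t$, the set $E_t$ contains at most $M$ disjoint open sets $E^i$ such that $|E_t\setminus\bigcup_iE^i|\le\varepsilon^K$ and*
$$\inf_{b\in\mathbb R}\int_{E^i}|u-b|\le\varepsilon^{-\theta}\int_{E^i}|\nabla u|$$
*for every bounded $C^1$ function $u$ on $E^i$ with bounded gradient.*

### 2.3. A comparison lemma for almost invariant measures

Let $\kappa,h>0$, and let $\Sigma$ be a finite list of nonnegative numbers containing $0$. In the application, $\Sigma$ lists the volumes at which a bottleneck may occur. Define
$$I(v)=\min_{\sigma\in\Sigma}\big(\kappa|v-\sigma|+hv\big),\qquad J(a)=\sum_{\sigma\in\Sigma}\frac1{\kappa|a-\sigma|+ha}\ge\frac1{I(a)},$$
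$$F(v)=\int_0^\infty\min(v,a)\,\frac{J(a)}{\sqrt a}\,da,\qquad\Gamma=\frac{2\,\#\Sigma}{\kappa}\log\Big(1+\frac\kappa h\Big).$$
The function $F$ is increasing and concave, and $\int_s^{2s}J\le\Gamma$ for all $s>0$. Summing over dyadic intervals, and keeping only $\sigma=0$ for the lower bound, we get
$$\frac{4\sqrt v}{\kappa+h}\le F(v)\le7\Gamma\sqrt v,\qquad\int_v^\infty\frac{J(a)}{\sqrt a}\,da\le\frac{4\Gamma}{\sqrt v}.\tag{2}$$

**Remark 2.4.** The term $\Psi(\sigma,v)$ contributed by $\sigma$ to $F(v)$ is increasing and concave in $v$, and satisfies $\Psi(s\sigma,sv)=\sqrt s\,\Psi(\sigma,v)$. So, if $v$ and each $\sigma$ are multiplied by factors in $[1/t,t]$, then $F(v)$ changes by a factor at most $t^{3/2}$.

**Lemma 2.5.** *Let $\mu$ be a measure and $P$ a substochastic kernel on $\mathbb R^d$, and let $\mu(D)<\infty$. Let $\ell,\eta>0$ satisfy $\ell(\kappa+h)\le1$ and $\eta\Gamma\le\ell/400$. Assume that for every Borel set $A\subset D$ there is a number $\Phi$ such that $w=P\mathbf 1_A$ satisfies*

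1. $\int w\,d\mu\le\mu(A)+\eta\Phi$,
2. $\int\min(w,1-w)\,d\mu\ge\Phi$,
3. $\Phi\ge\ell\,I(\mu(A))$.

*If a measure $\nu$ satisfies $\nu(A)\le F(\mu(A))$ for all Borel sets $A$, then*
$$\nu P(A)\le(1-\lambda)F(\mu(A))\quad\text{for all }A\subset D,\qquad\text{where }\lambda=\frac{\ell^2h}{700\,\Gamma}.$$

**Proof.** Notice that $\eta\le1/4$, because $\Gamma\ge\log2/(\kappa+h)$. Put $v=\mu(A)$. If $v=0$, conditions 1 and 2 give $w=0$ $\mu$-almost everywhere, and there is nothing to prove.

Let $V=\mu(\{w>s\})$, where $s$ is uniform on $(0,1)$. Then
$$\nu P(A)=\int_0^1\nu(\{w>s\})\,ds\le\mathbb EF(V),\qquad\mathbb EV\le v+\eta\Phi.$$
The mean absolute deviation of $V$ from its median $\mu(\{w>1/2\})$ equals $\int\min(w,1-w)\,d\mu$. Hence $\mathbb E|V-a|\ge\Phi$ for all $a$.

By Jensen's inequality,
$$\mathbb E\min(V,a)\le\min(v,a)+\eta\Phi\,\mathbf 1_{\{a>v\}}.$$
For $v\le a\le v+\ell I(v)/4$, the identity $2\min(V,a)=V+a-|V-a|$ gives the better bound
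$$\mathbb E\min(V,a)\le\min(v,a)-\Phi/4.$$
On this interval $a\le2v$ and $I(a)\le2I(v)$, so the integral of $J(a)/\sqrt a$ over it is at least $\ell/(12\sqrt v)$. Together with (2), this yields
$$\mathbb EF(V)\le F(v)+\frac\Phi{\sqrt v}\Big(4\eta\Gamma-\frac\ell{48}\Big)\le F(v)-\frac{\ell\,\Phi}{100\sqrt v}.$$
We conclude with $\Phi\ge\ell hv$ and (2). ∎

## 3. Asymptotic behavior of noisy gradient and subgradient algorithms

### 3.1. Definition

In this section $f$ is tame and locally Lipschitz, and $\gamma_n=a_1(n+n_0)^{-\alpha}$ with $a_1,n_0>0$.

**Definition 3.1.** We consider two kinds of processes.

**(a)** *Noisy gradient algorithm.* The function $f$ is $C^3$, $0<\alpha<\frac2{d+3}$, and
$$x_{n+1}=x_n-\gamma_n\big(\nabla f(x_n)+\xi_{n+1}\big).$$
The $\xi_n$ are i.i.d., with an exponential moment and a bounded density which is bounded below near $0$. Their first and third moments vanish, and their covariance is a positive multiple of the identity. Examples are centered isotropic Gaussian vectors and the uniform law on a centered ball. We set $T_n=\gamma_n^{-(d+3)/2}$.

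**(b)** *Noisy subgradient algorithm.* Here $\varepsilon_n=a_2(n+n_0)^{-\beta}$ with $a_2>0$ and $0<3\beta<\alpha<1-d\beta$, and
$$x_{n+1}=x_n-\gamma_n\,g(x_n,\zeta_{n+1})+\sqrt{2\gamma_n\varepsilon_n}\,\xi_{n+1}.$$
The $\xi_n$ are independent standard Gaussian vectors, and the $\zeta_n$ are i.i.d. and independent of them. The measurable map $g$ is locally bounded in $x$, uniformly in $\zeta$, and $\mathbb Eg(x,\zeta)=\nabla f(x)$ for almost every $x$. We set $T_n=\gamma_n^{-1}\varepsilon_n^{-d}$.

In both cases $T_n=O(n^{1-c})$ for some $c>0$. Case (b) includes every measurable selection of $\partial f$, as well as minibatch gradients computed by automatic differentiation (Bolte and Pauwels (2021)).

### 3.2. Convergence to local minima

Our main result is the following.

**Theorem 3.2.** *In cases (a) and (b), almost surely on the event $\{\sup_n|x_n|<\infty\}$, there is a strict local minimum set $S$ of $f$ such that $\operatorname{dist}(x_n,S)\to0$.*

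In particular, the limit points of the empirical measures are supported by $S$. If the sublevel sets of $f$ are connected, then $S=\operatorname{argmin}f$, because $S$ is open and closed in a sublevel set. Theorem 3.2 follows from a quantitative statement.

**Theorem 3.3.** *Let $R,\delta,\theta_0>0$, and let $U$ be a neighborhood of $\mathcal M_R$. For all large $n$ and all $x\in B_R$, conditionally on $x_n=x$, the following holds with probability at least $1-n^{-2}$. There is a time $\tau\in[n,\,n+T_nn^{\theta_0}]$ such that $x_\tau\in U$ or $|x_\tau|>R$, and $f(x_k)\le f(x)+\delta$ for $n\le k<\tau$.*

We first set up the notation and establish three lemmas. Shrinking $U$, we may take it of the form $\{\operatorname{dist}(\cdot,\mathcal M_R)<\text{const}\}$, which is definable.

In case (a), we multiply $f$, $\xi_k$ and $\gamma_k$ by constants, so that $x_{k+1}=x_k+\gamma_k(\xi_{k+1}-\nabla f(x_k))$ and the covariance is $2\,\mathrm{Id}$. We then put $\varepsilon_k=\gamma_k$. In both cases $\varepsilon_k$ is the temperature, and $\ell_k=\sqrt{\gamma_k\varepsilon_k}$ is the length of a step.

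We modify $f$ and $g$ outside $B_{R+2}$. In case (a) we make the derivatives of $f$ of orders one to three bounded. In case (b) we make $f$ Lipschitz and $g$ bounded.

Fix a small $\theta>0$ and a large $K$, to be chosen in Lemma 3.6. For large $n$, write
$$\varepsilon=\varepsilon_n,\qquad\ell=\ell_n,\qquad H=K\log(1/\varepsilon),\qquad\Lambda=\log^2(1/\varepsilon),$$
$$r=\varepsilon^{1/2+\theta},\ \ G=\varepsilon^{1/2-\theta}\ \text{ in case (a)},\qquad r=\varepsilon\ \text{ in case (b)}.$$
Notice that $\Lambda\ell=o(r)$. We only consider times $k\in[n,n+2T]$, where $T=T_n\varepsilon^{-(d+3)\theta}$. For small $\theta$ we have $T\le T_nn^{\theta_0}$ and $T\le n^{1-c}$.

Given a level $L\in\mathbb R$, let
$$D=\{x\in B_R\setminus U:\ L<f(x)<L+3H\varepsilon,\ \ |\nabla f(x)|<G\},$$
the last condition being omitted in case (b). Let $N$ be the number of closed cubes of the grid $r\mathbb Z^d$ which meet $D'=\{\operatorname{dist}(\cdot,D)\le\ell\}$. The constants $c$, $C$ and those in $O(\cdot)$ do not depend on $n$, $k$ or $L$.

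Let $P_k$ be the transition kernel at time $k$, killed when $|\xi_{k+1}|>\Lambda$. The killing probability is smaller than any power of $1/n$. Our reference measure $\mu_k$ has density
$$m_k=\exp\big(-(f_k-L)/\varepsilon_k\big).$$
In case (a), $f_k=f$. In case (b), $f_k(x)=\int f(x-\ell_kz)\,\mathcal K(z)\,dz$, where $\mathcal K$ is the Schwartz function with Fourier transform $|\omega|^2/(e^{|\omega|^2}-1)$. Then $f_k-f=O(\ell)$ and $f_{k+1}-f_k=O(\ell/n)$.

Within distance $O(r)$ of $D$, the function $f$ varies by $O(\varepsilon)$ over distances $O(r)$, and
$$c\le m_k\,e^{(f-L)/\varepsilon}\le C,\qquad\log(m_{k+1}/m_k)=O(H/n).\tag{3}$$

The first lemma says that $\mu_k$ is invariant up to a small flux. It is proved in Appendix B. We write $P_k^*m_k$ for the density of $\mu_kP_k$.

**Lemma 3.4.** *There is a vector field $\mathbf F$ such that, on $D'$,*
$$P_k^*m_k-m_k\le\operatorname{div}\mathbf F,\qquad|\operatorname{div}\mathbf F|+\ell^{-1}|\mathbf F|\le\ell\,\varepsilon^{3\theta}m_k.$$

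**Lemma 3.5.** *The set $D$ contains a bounded number of disjoint sets $E^i$, independent of $k$, with the following property. The hypotheses of Lemma 2.5 hold for $(\mu_k,P_k,D)$, with*
$$\kappa=c\,\varepsilon^\theta,\qquad h=\frac c{rN},\qquad\eta=C\ell\,\varepsilon^{3\theta},$$
*and with $\Sigma$ the list of all sums of subfamilies of $(\mu_k(E^i))_i$. Moreover $\Gamma\le\varepsilon^{-2\theta}$.*

**Proof.** We drop the index $k$. Choose $c_0\in(0,1)$ such that, for $x\in D'$, the density of $P(x,\cdot)$ is at least $c\ell^{-d}$ on the ball of center $x$ and radius $c_0\ell$. Given $A\subset D$, let $\rho(x)$ be the proportion of this ball occupied by $A$, and set
$$\Pi=\int\rho(1-\rho)\,d\mu.$$
Let $u=\varphi*\mathbf 1_A$, where $\varphi$ is a smooth probability density supported in $B_{c_0\ell}$ with $\varphi+\ell|\nabla\varphi|\le C\ell^{-d}$. Then
$$\int\Big(\min(u,1-u)+\ell|\nabla u|+|u-\mathbf 1_A|\Big)d\mu\le C\,\Pi.\tag{4}$$
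Indeed, the first two terms are pointwise at most $C\rho(1-\rho)$. For the third, $2\rho(1-\rho)$ is the average of $|\mathbf 1_A(y)-\mathbf 1_A(y')|$ over pairs of points of the ball. By Fubini's theorem and (3),
$$\Pi\ge c\,\ell^{-d}\iint_{|y-y'|\le c_0\ell}|\mathbf 1_A(y)-\mathbf 1_A(y')|\,m(y)\,dy\,dy',$$
and the right-hand side is at least $c\int|u-\mathbf 1_A|\,d\mu$.

*Step 1: conditions 1 and 2.* We have $\min(w,1-w)\ge c\rho(1-\rho)$, so condition 2 holds with $\Phi=c\,\Pi$. By Lemma 3.4 and (4),
$$\int w\,d\mu-\mu(A)\le\int_A\operatorname{div}\mathbf F=\int(\mathbf 1_A-u)\operatorname{div}\mathbf F-\int\nabla u\cdot\mathbf F\le C\ell\,\varepsilon^{3\theta}\,\Pi.$$

*Step 2: there is no barrier.* Let $Q$ be a cube meeting $D'$, and pick $x\in D$ within distance $Cr$ of $Q$. By Lemma 2.2, a connected set $Z\subset\{f\le f(x)\}$ joins $x$ to a point whose distance to $D$ is at least a fixed positive constant.

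Following the cubes which meet $Z$, we find distinct cubes $Q=Q_0,Q_1,\dots,Q_p$, each within distance $Cr$ of $Z$ and of the previous cube, such that $Q_p$ is the first one which misses $D'$. Thus $u=0$ on $Q_p$.

Let $Q_i^*$ be a fixed large dilate of $Q_i$. By the Poincaré inequality, the means of $u$ on $Q_i$ and $Q_{i+1}$ differ by at most $Cr^{1-d}\int_{Q_i^*}|\nabla u|$. The $Q_i^*$ have bounded overlap, and $m\ge c\,m(x)$ on them by (3). Therefore
$$\int_Qu\,d\mu\le Cr\int|\nabla u|\,d\mu.$$
Summing over the $N$ cubes and using (4), we obtain
$$\mu(A)\le C\,rN\,\Pi/\ell.\tag{5}$$

*Step 3: there are few bottlenecks.* Cut $D$ according to the value of $f$ into slices of height $\frac\theta2\varepsilon\log(1/\varepsilon)$. There are at most $6K/\theta+1$ slices, and $m$ varies by a factor at most $C\varepsilon^{-\theta/2}$ on each. All the slices belong to one definable family, whose parameters are $G$ and the two bounds on $f$.

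Apply Proposition 2.3 to each slice, with $\theta/2$ and a large exponent. We get boundedly many disjoint sets $E^i$ and numbers $b_i$ with
$$\int_{E^i}|u-b_i|\,d\mu\le C\varepsilon^{-\theta}\int_{E^i}|\nabla u|\,d\mu.$$
The sets $E^i$ do not depend on $k$ or $A$, and the measure of $E^0=D\setminus\bigcup_{i\ge1}E^i$ is at most any prescribed power of $\varepsilon$.

If $b_i\le1/2$, then $u\le\min(u,1-u)+2|u-b_i|$. If $b_i>1/2$, the same bound holds for $1-u$. Hence (4) gives
$$\sum_{i\ge1}\min\big(\mu(A\cap E^i),\,\mu(E^i\setminus A)\big)\le C\varepsilon^{-\theta}\,\Pi/\ell.$$
On $D$ we have $c\,\varepsilon^{3K}\le m\le C$, so $\sup u\le C\ell^{-d}\varepsilon^{-3K}\mu(A)$. Since $N\le Cr^{-d}$, it follows from (4) and (5) that $\mu(A\cap E^0)\le C\,\Pi/\ell$, provided the prescribed power is large enough. Consequently
$$\operatorname{dist}(\mu(A),\Sigma)\le C\varepsilon^{-\theta}\,\Pi/\ell.$$
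With (5), this is condition 3.

Finally, $\#\Sigma$ is bounded and $cr^{d-1}\le h\le c/r$. Thus $\Gamma\le C\varepsilon^{-\theta}\log(1/\varepsilon)\le\varepsilon^{-2\theta}$, and the inequalities $\ell(\kappa+h)\le1$ and $\eta\Gamma\le\ell/400$ hold for large $n$. ∎

**Lemma 3.6.** *Let $K$ be large enough. Suppose that, at a time $k_0\le n+T$, the process is at a point of $D$ where $f\le L+H\varepsilon$. With probability at least $1-n^{-4}$, it leaves $D$ within $\varepsilon^{-3\theta}rN\ell^{-2}$ steps, at a point where $f<L+3H\varepsilon$.*

**Proof.** Let $\nu_k$ be the law at time $k$ of the process with kernels $P_k$, killed on leaving $D$. Let $F_k$ be the function of Section 2.3 given by Lemma 3.5 at time $k$.

The density of $\nu_{k_0+1}$ with respect to $\mu_{k_0+1}$ is at most $C\ell^{-d}e^H$. Using $\min(1,s)\le\sqrt s$ and (2), we get
$$\nu_{k_0+1}(A)\le C\ell^{-d/2-1}e^{H/2}\,F_{k_0+1}(\mu_{k_0+1}(A)).$$
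We now iterate Lemma 2.5. By (3) and Remark 2.4, replacing $(F_k,\mu_k)$ by $(F_{k+1},\mu_{k+1})$ costs a factor $e^{O(H/n)}$. The product of these factors is at most $2$, because $HT/n\to0$. By (2), for all $A\subset D$,
$$\nu_k(A)\le\ell^{-d-2}\,e^{H/2}\,e^{-\lambda(k-k_0-1)}\sqrt{\mu_k(A)}.\tag{6}$$

Take first $A=D$, for which $\mu_k(A)\le C$. The probability of surviving $H/\lambda+2$ steps is at most $C\ell^{-d-2}e^{-H/2}$. Moreover $H/\lambda+2\le\varepsilon^{-3\theta}rN\ell^{-2}\le T$.

Take next $A=D\cap\{f\ge L+2H\varepsilon\}$, for which $\mu_k(A)\le Ce^{-2H}$. Then $\nu_k(A)\le C\ell^{-d-2}e^{-H/2}$ at each of these times. One step changes $f$ by $O(\varepsilon)$, so the process cannot exit into $\{f\ge L+3H\varepsilon\}$ without visiting $A$.

Since $e^{-H/2}=\varepsilon^{K/2}$, a union bound concludes the proof. ∎

We can now prove the two theorems.

**Proof of Theorem 3.3.** In case (a), we first show that the process descends quickly from a point $z\in B_R$ where $q=\nabla f(z)$ satisfies $|q|\ge G$. Run it for $\lceil\varepsilon^{-1+\theta}\rceil$ steps, and let $t\asymp\varepsilon^\theta$ be the sum of the step sizes. By Bernstein's inequality, outside an event of probability at most $n^{-4}$, all partial sums of $\gamma_k\xi_{k+1}$ are bounded by $\Lambda\varepsilon^{(1+\theta)/2}=o(t|q|)$.

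By Gronwall's lemma, the iterates then stay within $O(t)$ of $z$, and the last one is $z-tq+o(t|q|)$. So $f$ has decreased by at least $t|q|^2/2\ge c\,\varepsilon^{1-\theta}$, which exceeds $3H\varepsilon$. We call this a *steep run*.

Let $L_j=jH\varepsilon$ for $j\in\mathbb Z$, and let $D_j$ and $N_j$ correspond to $L=L_j$. As long as the process is in $B_R\setminus U$, we divide its trajectory into stages. A stage starting at a point where $L_j<f\le L_{j+1}$ consists of waiting for the exit from $D_j$. If the exit point lies in $B_R\setminus U$ and satisfies $f>L_j$, a steep run is appended.

By Lemma 3.6, with probability at least $1-2n^{-4}$, the stage ends in $U$, outside $B_R$, or in $\{f\le L_j\}$. During the stage, $f$ exceeds its initial value by at most $o(1)$.

On these events each index $j$ is used at most once, so there are $O(1/\varepsilon)$ stages. A cube is counted in $N_j$ for a bounded number of indices $j$, because $f$ varies by $O(\varepsilon)$ near any cube which is counted. Hence $\sum_jN_j\le Cr^{-d}$, and the total time spent in the sets $D_j$ is at most
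$$C\varepsilon^{-3\theta}r^{1-d}\ell^{-2}\le C\,T_n\,\varepsilon^{-(d+2)\theta}.$$
In case (a), the steep runs add $O(\varepsilon^{-2})=O(T_n)$ steps. The total is less than $T$, and the probability that some stage fails is $O(n^{-4}/\varepsilon)\le n^{-2}$. ∎

**Proof of Theorem 3.2.** Fix $R$ and work on the event $\{\sup_n|x_n|\le R\}$, on which $x_{n+1}-x_n\to0$ almost surely. Let $S_1,\dots,S_p$ be the strict local minimum sets forming $\mathcal M_R$, with values $b_1,\dots,b_p$.

For small $s>0$, their closed $2s$-neighborhoods are disjoint, and there is $\delta>0$ such that $f\ge b_i+4\delta$ on the shell $\{s\le\operatorname{dist}(\cdot,S_i)\le2s\}$. Let
$$U_i=\{\operatorname{dist}(\cdot,S_i)<s,\ f<b_i+\delta\},\qquad U=\bigcup_iU_i.$$
By the Borel–Cantelli lemma, the event of Theorem 3.3 almost surely occurs for all large $n$. In particular, the process visits some $U_i$ infinitely often.

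Whenever it leaves $U_i$ at a late time, it does so at a point where $f<b_i+2\delta$. It then returns to $U$ before $f$ exceeds $b_i+3\delta$. It cannot cross the shell in the meantime, so it returns to $U_i$. Thus $\operatorname{dist}(x_n,S_i)\le2s$ for all large $n$. It remains to let $s\to0$ and $R\to\infty$ along sequences. ∎

## 4. A polynomial trap

In dimension one, the exponent $2/(d+3)=1/2$ agrees with the known thresholds for very flat traps (Karatapanis (2021)). We show that it is optimal in every higher dimension. Write $z=(x,y)\in\mathbb R\times\mathbb R^{d-1}$ and, for integers $p,N\ge2$, let
$$f(x,y)=x^{2p}|y|^2+|y|^{2N}-x^{2N}.$$
The origin is the only critical point of $f$, and it is not a local minimum.

**Theorem 4.1.** *Let $d\ge2$ and $\frac2{d+3}<\alpha\le\frac12$. Let $(z_n)$ follow the recursion (a), with bounded noise of covariance $2\,\mathrm{Id}$ and $z_0=0$. For suitable $p$ and $N$, and all large $n_0$, we have $\mathbb P(z_n\to0)\ge1/2$.*

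**Proof.** Put $2q=(p-1)(d-1)$ and $s=2+\frac{q-1}{p+1}$. Since $s\to\frac{d+3}2$ as $p\to\infty$, we can choose $p$ and then $N$ so that $q\ge2$ and $\alpha(s-q/N)>1$.

Let $\chi$ be a smooth function on $\mathbb R_+$, constant on $[1,\infty)$, such that
$$\chi(0)=1,\qquad\chi'(0)=-(p-1),\qquad-(p-1)\le\chi'\le0,\qquad\chi\ge1-\tfrac1{2p}.$$
Set $\psi=x^2\chi(|y|^2/x^2)$ and $u=\psi^q$. Then $u\asymp|x|^{2q}$, and $|\nabla^ju|\le C|x|^{2q-j}$ for $j\le3$.

Evaluate $\chi$ and $\chi'$ at $t=|y|^2/x^2$. Since $\chi'(t)=0$ when $|y|\ge|x|$,
$$\nabla f\cdot\nabla\psi=4\big(p\,x^{2p}|y|^2-Nx^{2N}\big)(\chi-t\chi')+4\big(x^{2p}|y|^2+N|y|^{2N}\big)\chi'\ \ge\ 2x^{2p}|y|^2-Cx^{2N}.$$
On the axis $y=0$, we have
$$\Delta u=2q\big(2q-1-(p-1)(d-1)\big)|x|^{2q-2}=-2q|x|^{2q-2}.$$
By homogeneity, $\Delta u\le-q|x|^{2q-2}$ in a cone $\{|y|\le c|x|\}$.

Let $\mathcal R_n=\{x^{2N}\le\delta\gamma_n,\ |y|\le\delta\}$, with $\delta$ small, and write $\gamma=\gamma_n$. For $z_n=(x,y)\in\mathcal R_n$, Taylor's formula bounds the conditional mean of $u(z_{n+1})-u(z_n)$ by
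$$-\gamma\nabla f\cdot\nabla u+\gamma^2\Delta u+C\gamma^2|\nabla f|^2|x|^{2q-2}+C\gamma^3(|x|+\gamma)^{2q-3}.$$
In the cone, this is at most $-c\gamma^2|x|^{2q-2}+C\gamma^{2q}$. Outside the cone, it is at most $C\gamma^2|x|^{2q-2}-c\gamma|x|^{2q+2p}+C\gamma^{2q}$. In both cases it is at most
$$-c\gamma^2|x|^{2q-2}+C\gamma^s.$$

Now $u\le x^2|x|^{2q-2}$, $|x|$ is small on $\mathcal R_n$, and $\gamma_n^2\ge c/(n+n_0)$. For large $n_0$, the negative term therefore absorbs the growth of $\gamma_n^{-q/N}$, and
$$\gamma_n^{-q/N}u(z_n)-C\sum_{i<n}\gamma_i^{s-q/N}$$
is a supermartingale until the first time $z_n\notin\mathcal R_n$. If this exit is due to $x_n^{2N}>\delta\gamma_n$, then $\gamma_n^{-q/N}u(z_n)\ge c\,\delta^{q/N}$. The probability of such an exit is thus at most $C_\delta\sum_i\gamma_i^{s-q/N}$, which tends to $0$ as $n_0\to\infty$.

Before the exit, $|y_n|^2$ has increments $O(\gamma_n)$, with conditional mean at most $-2N\gamma_n|y_n|^{2N}+C\gamma_n^2$. Fix $\delta'\le\delta$. By the exponential supermartingale inequality, an excursion of $|y|$ from $\delta'/2$ to $\delta'$ starting at time $n$ has probability at most $e^{-c(\delta')/\gamma_n}$. Since $\sum\gamma_n=\infty$, every excursion ends.

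Taking $\delta'=\delta$, the probability of an exit due to $|y_n|>\delta$ also tends to $0$ as $n_0\to\infty$. Letting $\delta'\to0$ and using the Borel–Cantelli lemma, we get $y_n\to0$ almost surely when there is no exit. In that case $x_n\to0$ as well. ∎

**Remark 4.2.** Several questions remain open. We do not treat the critical value $\alpha=2/(d+3)$, and we do not claim that the condition $\alpha>3\beta$ in case (b) is necessary. Isotropy is used in Lemma 3.4. Anisotropic noise and nonsmooth functions are covered only by case (b), where the added Gaussian noise dominates that of the oracle.

## Appendix A. Proof of Proposition 2.3

We use the decomposition into L-regular cells of Kurdyka (1992), in the version for definable families due to Kurdyka and Parusiński (2006). It implies the following statement.

*Let $(E_t)$ be a definable family of subsets of a ball of $\mathbb R^d$, $d\ge2$. There are a constant $C_0$ and finitely many definable families $(Z^i_t)$ such that each $E_t$ is, up to a null set, the disjoint union of its subsets $Z^i_t$. In suitable orthonormal coordinates, each nonempty $Z^i_t$ has the form*
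$$\{(x',s):\ x'\in E',\ a_-(x')<s<a_+(x')\},$$
*where $E'$ is open and the functions $a_\pm$ are $C^1$, with $|\nabla a_\pm|\le C_0$.*

We argue by induction on $d$. For $d=1$, each $E_t$ is a union of boundedly many intervals and points, and the claim is clear.

Let $d\ge2$ and consider one cell as above, with thickness $\tau=a_+-a_-$. Cut its base into the sets
$$E'_j=\{\varepsilon^{(j+1)\theta/3}\le\tau<\varepsilon^{j\theta/3}\},\qquad-1\le j\le3(K+1)/\theta.$$
The part of the cell lying over the rest of the base has measure $O(\varepsilon^{K+1})$. With the choice of coordinates and the two thresholds as additional parameters, all the $E'_j$ belong to one definable family. Apply the induction hypothesis to it, with $\theta/3$ and $K+1$. The total volume discarded is $O(\varepsilon^{K+1})$.

Let $E''\subset E'_j$ be one of the resulting open sets, and let $E$ be the part of the cell over $E''$. Given $u$, put
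$$\bar u(x')=\int_0^1u\big(x',a_-(x')+s\,\tau(x')\big)\,ds.$$
This function is $C^1$ and bounded, with bounded gradient. We have
$$\int_E|u-\bar u|\le C\int_E|\nabla u|,\qquad\tau|\nabla\bar u|\le C\int_{a_-}^{a_+}|\nabla u|\,ds.$$
Since $\tau$ varies by a factor at most $\varepsilon^{-\theta/3}$ on $E''$,
$$\inf_b\int_{E''}\tau\,|\bar u-b|\le\varepsilon^{-2\theta/3}\int_{E''}\tau\,|\nabla\bar u|\le C\varepsilon^{-2\theta/3}\int_E|\nabla u|.$$
This gives the result for small $\varepsilon$. ∎

## Appendix B. Proof of Lemma 3.4

We drop the index $k$. Within the time window, $\varepsilon_k\sim\varepsilon$ and $\ell_k\sim\ell$.

**Case (a).** Write $\mathbb E'$ for the expectation restricted to $\{|\xi|\le\Lambda\}$, and put $p_0=\mathbb E'1\le1$. For fixed $\xi$ and $s\in[0,1]$, the map
$$x\mapsto y=x+s\gamma(\xi-\nabla f(x))$$
is a diffeomorphism of $\mathbb R^d$. Regarding $x$ as a function of $y$, set
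$$\omega_s=\frac{m(x)}{m(y)\det(\mathrm{Id}-s\gamma\nabla^2f(x))}.$$
Integrate the derivative of a test function along each jump, and change variables. This gives $P^*m=m\,\mathbb E'\omega_1$ and
$$P^*m-p_0m=\operatorname{div}\mathbf F,\qquad\mathbf F=-\gamma\,m\int_0^1\mathbb E'\big[(\xi-\nabla f(x))\,\omega_s\big]\,ds.$$

Let $y\in D'$, $q=\nabla f(y)$ and $Q=\nabla^2f(y)$. Then $|q|\le2G$ and $\gamma\le G^2$. Below, $\tilde O$ hides powers of $\Lambda$. Taylor's formula gives
$$\nabla f(x)=q-s\gamma Q\xi+\tilde O(G^3),\qquad\omega_s=1+s\,q\cdot\xi+W_s(\xi)+\tilde O(G^3),$$
where
$$W_s(\xi)=-s|q|^2+\frac{s^2}2(q\cdot\xi)^2-\frac{s^2\gamma}2\,\xi\cdot Q\xi+s\gamma\operatorname{tr}Q.$$
The truncation changes $p_0$ and the moments of $\xi$ by less than any power of $\varepsilon$. Since the covariance is $2\,\mathrm{Id}$, we have $\mathbb EW_1=0$. Since the first and third moments vanish, we have $\mathbb E[\xi W_s]=0$. Therefore
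$$\mathbb E'\omega_1=p_0+\tilde O(G^3),\qquad\mathbb E'\big[(\xi-\nabla f(x))\,\omega_s\big]=(2s-1)q+\tilde O(G^3).$$
The term $(2s-1)q$ integrates to zero over $[0,1]$. Hence
$$|\operatorname{div}\mathbf F|+\gamma^{-1}|\mathbf F|=\tilde O(G^3)\,m=\tilde O(\varepsilon^{3/2-3\theta})\,m,$$
which is enough when $\theta<1/12$.

**Case (b).** Killing decreases $P^*m$, so we may ignore it. Take $\ell$ as the unit of length and put $\varrho=\ell/\varepsilon=\gamma/\ell$. The step becomes $z\mapsto z-\varrho g+\sqrt2\,\xi$.

The function $\phi(z)=f(\ell z)/\ell$ has the same Lipschitz constant as $f$, and $\mathbb Eg=\nabla\phi$ almost everywhere. The density $m$ is proportional to $e^{-\varrho\psi}$, where $\psi=\mathcal K*\phi$ has bounded first and second derivatives.

Let $\mathcal N_s$ be the kernel of $e^{s\Delta}$, and put $\mathcal N=\mathcal N_1$ and $\Theta=\int_0^1\mathcal N_s\,ds$. Then $\mathcal N*m-m=\operatorname{div}(\Theta*\nabla m)$. Taking Fourier transforms shows that $\Theta*\mathcal K=\mathcal N$.

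Since $P^*m(y)=\int m(z)\,\mathbb E\,\mathcal N(y-z+\varrho g)\,dz$, we have $P^*m-m=\operatorname{div}\mathbf F$ with
$$\mathbf F(y)=-\varrho\,\Theta*(m\nabla\psi)(y)+\varrho\int_0^1\!\!\int m(z)\,\mathbb E\big[g\,\mathcal N(y-z+s\varrho g)\big]\,dz\,ds.$$
The kernels have Gaussian tails, and $m(z)/m(y)=1+O(\varrho|y-z|e^{C|y-z|})$. Consequently
$$\mathbf F/m=\varrho\,\big(\mathcal N*\nabla\phi-\Theta*\nabla\psi\big)+O(\varrho^2)=O(\varrho^2).$$
For the divergence, put the derivative on $m\nabla\psi$ in the first term and on $\mathcal N$ in the second. The same estimate gives
$$\operatorname{div}\mathbf F/m=\varrho\,\Delta\big(\mathcal N*\phi-\Theta*\psi\big)+O(\varrho^2)=O(\varrho^2).$$
In the original units, $|\operatorname{div}\mathbf F|+\ell^{-1}|\mathbf F|\le C\ell^2\varepsilon^{-2}m$. Finally, $\ell\varepsilon^{-2}=(\gamma/\varepsilon^3)^{1/2}$ is of the order of a positive power of $\varepsilon$, because $\alpha>3\beta$. The lemma follows for small $\theta$. ∎
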